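# The sl(N) concordance invariants are linearly independent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gornik's deformation of Khovanov–Rozansky homology gives a concordance homomorphism $s_N$ for each $N\ge2$. We prove Lewark's conjecture that $\tau,s_2,s_3,\dots$ are linearly independent. They remain independent on topologically slice knots. The proof computes every $s_N$ on an explicit infinite family of knots.

## 1. Introduction

A *slice-torus invariant* is a homomorphism $\nu$ from the smooth concordance group to $\mathbb R$ such that $\nu\le 2g_4$, with equality on positive torus knots [Li, Le1]. Twice the Ozsváth–Szabó invariant $\tau$ is an example. From Gornik's deformation [Go] of $\mathfrak{sl}(N)$ homology [KR], Lobb and Wu obtained a slice-torus invariant $s_N$ for each $N\ge2$ [Lo1, Lo2, Wu1]. We normalise it as in [Le1], so that $s_2$ is Rasmussen's invariant. The rescaling
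$$v_N=-\tfrac{N-1}{2}\,s_N$$
takes integer values.

Lobb asked how the $s_N$ are related [Lo2]. Lewark made the following conjecture [Le1], which is raised again in [LL].

**Conjecture.** *The invariants $\tau,s_2,s_3,\dots$ are linearly independent.*

The best previous result I know of is [Le1, Theorem 1]:

* Neither $\tau$ nor $s_2$ is a linear combination of the $s_N$ with $N\ge3$.
* By computer calculation, $s_3$ is not a linear combination of the $s_N$ with $N\ge4$, and $\{\tau,s_2,s_3,s_N\}$ is independent for each fixed $N\ge4$.

Later work treats other potentials [LL], the relation with HOMFLY-PT homology [CG], and $\mathfrak{sl}(3)$ in positive characteristic [Sc]. To my knowledge, it was not known whether the $s_N$ span an infinite-dimensional space.

**Theorem 1.** *The knots $K_m$, $m\ge1$, defined in Section 2 satisfy*
$$v_N(K_m)=\max(0,\;m+1-N)\qquad\text{for all }N\ge2,$$
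*and $g_4(K_m)=-\tau(K_m)=m-1$.*

**Theorem 2.**

(a) *For every $n\ge2$, the homomorphism $(\tau,v_2,\dots,v_n)$ maps the concordance group of topologically slice knots onto $\mathbb Z^n$. In particular, Lewark's conjecture holds, and the convex set of slice-torus invariants is infinite-dimensional.*

(b) *Every integer sequence indexed by $N\ge2$ that is affine in $N$ for large $N$ equals $(v_N(K))_{N\ge2}$ for some topologically slice knot $K$. In particular, for each $n\ge 2$ there is a topologically slice knot with $s_n\ne0$ and $s_N=0$ for all $N\ne n$.*

**The idea.** Gornik deforms the relation $x^N=0$ to $x^N=a$. Once $a$ is invertible, the theory splits under idempotents that colour the strands by roots of this equation. For two strands with variables $x,y$, the sum of his idempotents over the colourings with equal colours is
$$e=\frac{1}{Nx^{N-1}}\cdot\frac{x^N-y^N}{x-y}.$$
It has a pole of order $N-1$.

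We find a tangle whose localised complex contains a cycle $\alpha e+\beta/x$, where $\alpha$ and $\beta$ have no poles and $\beta e=\beta$. When $m$ copies of the tangle are glued side by side, the simple poles accumulate. The pole of $e$ does not, because $e^2=e$. The glued cycle therefore has a pole of order $\max(m,N-1)$. This maximum is the source of the corner in Theorem 1.

## 2. The knots

Our tangles have four ends, NW, NE, SW and SE. We write $X*X'$ for $X$ glued to the left of $X'$. The closure $\operatorname{Num}$ joins NW to NE and SW to SE. The closure $\operatorname{Den}$ joins NW to SW and NE to SE. We use two boundary orientations.

*Upward* tangles are entered at SW and SE. For these, $XX'$ denotes $X$ placed on top of $X'$. We write $I$ for the trivial braid and $\sigma$ for the positive crossing.

*Antiparallel* tangles are entered at SW and NE. They are closed under $*$. We need three of them:

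* $H$, two horizontal arcs, which is the unit for $*$;
* $V$, two vertical arcs;
* $Q$, obtained from $V$ by inserting a full twist with two positive crossings.

For an upward tangle $X$, let $F(X)$ be the antiparallel tangle obtained by gluing a downward-oriented positive crossing to the right of $X$. If the unoriented $\sigma$ is the rational tangle $1$, then $Q$ is $-1/2$ and $F(\sigma^k)$ is $1+1/k$. Hence
$$F(I)=V,\qquad F(\sigma^{-1})=H,\qquad \operatorname{Num}(F(\sigma^{-2})*Q)=\text{the 2-component unlink}. \tag{1}$$

Let $Y$ be the upward tangle obtained from the 3-braid $\sigma_2\sigma_1^3\sigma_2$ by closing the third strand on the right. Define
$$T=F(Y\sigma^{-5}),\qquad P=\operatorname{Den}(T),\qquad K_m=\operatorname{Num}(\underbrace{T*\dots*T}_{m}*\,Q).$$
The tangle $T$ has no closed components and connects its ends as $H$ does. So $P$ and $K_m$ are knots. The knot $P$ is the closure of $\sigma_2\sigma_1^3\sigma_2\sigma_1^{-5}$. Up to mirror image it is the pretzel knot $P(5,-3,2)=10_{125}$.

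**Lemma 3.** *We have $g_4(K_m)\le m-1$. Every slice-torus invariant satisfies $\nu(P)\le0$ and*
$$\nu(K_m)\le m\,\nu(P)+2. \tag{2}$$

*Proof.* Smoothing one $\sigma_2$ turns $Y$ into $\sigma^3$, and hence turns $T$ into $F(\sigma^{-2})$. By (1), one band move turns $K_1$ into the 2-component unlink, so $K_1$ is slice. A second smoothing turns $F(\sigma^{-2})$ into $H$. This gives a genus one cobordism from $K_m$ to $K_{m-1}$, and the genus bound follows.

Changing one crossing of $Q$ turns $Q$ into $V$, and turns $K_m$ into the connected sum of $m$ copies of $P$. Now apply the crossing change inequality $0\le\nu(K_+)-\nu(K_-)\le2$ [Li, Le1]. Its upper bound gives (2). Its lower bound, with $m=1$, gives $\nu(P)\le0$. ∎

By [Le1], $|s_2(P)|=2$. The knot $P$ is quasi-alternating [CK], so $2\tau(P)=s_2(P)$ [MO]. Lemma 3 now gives $s_2(P)=2\tau(P)=-2$, and then
$$v_2(K_m)=-\tau(K_m)=g_4(K_m)=m-1. \tag{3}$$

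It remains to prove Theorem 1 for $N\ge3$. **In Sections 3–6 we fix $N\ge3$ and put $d=N-1\ge2$.**

## 3. Background

We use the graded form of Gornik's theory. Its potential is $x^{N+1}-(N+1)ax$ over $\mathbb C[a]$, with $\deg x=2$ and $\deg a=2N$. A tangle diagram $X$ has a bounded complex $C(X)$ over the homotopy category of graded matrix factorizations. For a closed diagram we regard $C(X)$ as a complex of $\mathbb C[a]$-modules, with homology $\mathrm{KR}(X)$.

The notation $X(i,j)$ means $X$ shifted up by $i$ in homological degree and by $j$ in quantum degree. We put $X\{j\}=X(0,j)$. Components of a differential are called *arrows*. An arrow $X(i,j)\to X'(i+1,j')$ is a morphism $X\to X'$ of degree $j-j'$. We suppress the internal $\mathbb Z/2$-shifts of factorizations, choosing that of $V$ so that saddles are even. We omit signs of arrows when they play no role.

We use the following known facts.

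**(F1) Invariance** [KR, Kr2, Wu2]. Gluing corresponds to tensor product. Reidemeister moves induce homotopy equivalences that are linear over the boundary variables. Variables at two points of the same strand act homotopically, and the resulting module structure on link homology is an invariant.

In particular, gluing on a crossing, on the side or below, preserves the property that a map is not null-homotopic. This is because gluing on the opposite crossing undoes the operation.

**(F2) The invariant $v_N$** [Lo2; Lo3, §1.2]. For a knot $K$, the module $\mathrm{KR}(K)$ has rank one over $\mathbb C[x]$, where $a=x^N$. Its free part lies in homological degree $0$. The least quantum degree of a homogeneous non-torsion class is $2v_N(K)-d$.

**(F3) Crossingless tangles** [KR, Kr2; Lo3, §2.1]. Put $x=x_{NW}$, $y=x_{SE}$ and
$$A=\mathbb C[x,y]/(x^N-y^N),\qquad \delta=x-y,\qquad \Delta=\sum_{i=0}^d x^iy^{d-i}.$$
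Then $\operatorname{End}(H)=\operatorname{End}(V)=A$. Each of $\operatorname{Hom}(H,V)$ and $\operatorname{Hom}(V,H)$ is free over $\mathbb C[x]$ on a saddle $S$ of degree $d$. After rescaling,
$$S\delta=\delta S=0,\qquad S^2=\Delta .$$
In particular, *a morphism between $H$ and $V$ of degree less than $d$ is zero*.

One circle has homology $\mathbb C[x]\{-d\}$, and two circles have homology $A\{-2d\}$. Up to nonzero scalars, merging a circle with variable $y$ into a strand with variable $x$ is the substitution $y\mapsto x$, and splitting it off is multiplication by $\Delta$. Splitting off a circle and then capping it is a nonzero scalar. Morphism spaces between crossingless diagrams are free over $\mathbb C[a]$, so $x$ acts injectively on them.

**(F4) The clasp** ([Kr1]; for this potential, [Lo3, §2.1]).
$$C(Q)\simeq\mathcal Q:=\big[H(0,-d)\xrightarrow{\ \delta\ }H(1,-d-2)\xrightarrow{\ S\ }V(2,-2d-2)\big].$$

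**(F5) Two-strand braids** (see [Kh, Ra]). Let $B$ be the thick edge. Put $u=x_{NW}-x_{SW}$ and $u'=x_{NW}-x_{SE}$. For $k\ge1$,
$$C(\sigma^{k})\simeq\big[I\xrightarrow{\chi_0}B\xrightarrow{u}B\xrightarrow{u'}B\xrightarrow{u}\cdots\big],\qquad
C(\sigma^{-k})\simeq\big[\cdots\xrightarrow{u}B\xrightarrow{u'}B\xrightarrow{u}B\xrightarrow{\chi_1}I\big].$$
The terms for $\sigma^{\pm k}$ are $I(0,\mp kd)$ and $B(\pm i,\mp(kd+2i-1))$ for $1\le i\le k$. These formulas follow by Gaussian elimination from $BB\cong B\{1\}\oplus B\{-1\}$, independently of the potential.

Closing the right strand turns $I$ into an arc tensored over $\mathbb C[x]$ with $A\{-d\}$. It turns $B$ into an arc tensored with $(A/\Delta)\{1-d\}$, and it turns $\chi_0$ into the quotient map [KR, Kr2].

We also use the standard perturbation lemma. In a bounded complex of complexes, the columns may be replaced by homotopy equivalent ones. The maps between adjacent columns may then be taken to be any representatives of the transported maps, at the cost of adding arrows that skip columns.

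## 4. The complex of $T$

### 4.1. Two building blocks

Let $Z_k$ be the complex with objects
$$H_i=H(-i,2i)\quad(0\le i\le k),\qquad V_i=V(-i-1,2i+d)\quad(1\le i\le k).$$
Its arrows are $S:V_i\to H_i$ for all $i$, $\ \delta:H_i\to H_{i-1}$ for odd $i$, and $\delta:V_i\to V_{i-1}$ for even $i$. Thus $Z_4$ is
$$H_0\xleftarrow{\delta}H_1\xleftarrow{S}V_1\xleftarrow{\delta}V_2\xrightarrow{S}H_2\xleftarrow{\delta}H_3\xleftarrow{S}V_3\xleftarrow{\delta}V_4\xrightarrow{S}H_4,$$
and $Z_1$ consists of the first three terms. Such zigzags for rational tangles are familiar when $N=2$; see [KWZ].

**Lemma 4.** $C(F(\sigma^{-k-1}))\simeq Z_k\{kd\}$ *for $k\ge0$.*

*Proof.* The inclusion $I\{d\}\to C(\sigma^{-1})$ has cone homotopy equivalent to $B(-1,d+1)$. It is not null-homotopic, since after braid closure it surjects onto the homology of the unknot. By (1), (F1) and (F3), $F$ takes it to a nonzero multiple of $S:V\{d\}\to H$. Hence
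$$F(B)(-1,d+1)\simeq\big[V(-1,d)\xrightarrow{S}H\big].$$

Apply $F$ to (F5). Up to the shift $\{kd\}$, we obtain a complex with columns
$$\Theta_k\to\dots\to\Theta_0\to V\{d\},\qquad \Theta_i=[V_i\xrightarrow{S}H_i],$$
where $V_0=V(-1,d)$. The map $\Theta_i\to\Theta_{i-1}$ is $x_{NW}-x_{SW}$ for odd $i$. For even $i$ it is $x_{NW}-x_{NE}$, after sliding a variable through the added crossing. The first of these acts as $\delta$ on $H$ and as $0$ on $V$. The second acts as $0$ on $H$ and as $\delta$ on $V$.

By homological degree, an arrow $g$ that skips a column goes from $H_i$ to $V_{i-2}$, or from $H_1$ to $V\{d\}$. The equation $\partial^2=0$ on $V_i$ gives $gS=0$. So $g=0$ by (F3).

Finally, $[\Theta_0\to V\{d\}]\simeq C(F(\sigma^{-1}))\simeq H$. The scalar arrow $V_0\to V\{d\}$ is therefore nonzero, since otherwise a shift of $V$ would be a summand of $H$. Cancelling this arrow leaves $Z_k$. ∎

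Next, close the right strand of $\sigma^3$ to get a long trefoil. By (F5), its complex is an arc tensored with
$$A\twoheadrightarrow A/\Delta\xrightarrow{\,0\,}A/\Delta\xrightarrow{\,\delta\,}A/\Delta .$$
The last map is injective, with cokernel $\mathbb C[x]/(x^d)$. So this complex of free graded $\mathbb C[x]$-modules is homotopy equivalent to
$$G=\mathbb C[x](0,-2d)\ \oplus\ \big[\mathbb C[x](2,-2d-4)\xrightarrow{\,x^d\,}\mathbb C[x](3,-4d-4)\big]. \tag{4}$$

### 4.2. A model for $C(T)$

**Lemma 5.** *$C(T)$ is homotopy equivalent to a complex $\mathcal T$ made of five blocks*
$$Z^1=Z_1,\quad Z^2=Z_1(1,-2),\quad Z^3=Z_4(2,-2),\quad Z^4=Z_4(4,-6),\quad Z^5=Z_4(5,-2d-6).$$
*Write $H_i^r,V_i^r$ for the objects of $Z^r$. The arrows between different blocks are:*

1. *a single arrow from $Z^1$ to $Z^2$, namely $\delta:V^1_1\to V^2_1$;*
2. *the arrows $x^d:H^4_i\to H^5_i$ and $x^d:V^4_i\to V^5_i$;*
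3. *some arrows from $Z^1$ and $Z^2$ to $Z^3$, $Z^4$ and $Z^5$.*

*Moreover, at least one arrow from $Z^2$ to $Z^4$ is nonzero.*

*Proof.* The two crossings $\sigma_2$ of $Y$ form a positive antiparallel clasp. By (F4),
$$C(Y)\simeq\big[C(\sigma^3)(0,-d)\longrightarrow C(\sigma^3)(1,-d-2)\xrightarrow{\ s\ }C(Y')(2,-2d-2)\big].$$
The first map is the difference of the variables on the two right legs of $\sigma^3$. The map $s$ is the saddle between those legs. The tangle $Y'$ is $I$ with the long trefoil tied into its left strand, so $C(Y')\simeq G\otimes_{\mathbb C[x]}I$.

Glue $\sigma^{-5}$ underneath, apply $F$, and use Lemma 4 and (4). This gives the five blocks and the arrows in 2 and 3. The two right legs of $\sigma^3$ lie on different strands. The first map is therefore homotopic to $\pm(x_{NW}-x_{NE})$ on $Z_1$, which gives 1.

For the last claim, let $p$ be the projection of $G$ onto its term of homological degree $2$. This is a chain map. It is not null-homotopic, because the differential of $G$ vanishes modulo $x$. The component $Z^2\to Z^4$ is obtained from $(p\otimes1)s$ by gluing on crossings. By (F1), it suffices to show that $(p\otimes1)s$ is not null-homotopic.

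Close the right strand. Then $s$ becomes the saddle that splits a circle off the long trefoil. Capping this circle turns $(p\otimes 1)s$ into a nonzero multiple of $p$, by (F3). ∎

The table lists all objects of $\mathcal T$ in homological degrees $-2$ to $2$, with their quantum shifts.

| block | $-2$ | $-1$ | $0$ | $1$ | $2$ |
|---|---|---|---|---|---|
| $Z^1$ | $V_1\{d+2\}$ | $H_1\{2\}$ | $H_0\{0\}$ | | |
| $Z^2$ | | $V_1\{d\}$ | $H_1\{0\}$ | $H_0\{-2\}$ | |
| $Z^3$ | $H_4\{6\}$, $V_3\{d+4\}$ | $H_3\{4\}$, $V_2\{d+2\}$ | $H_2\{2\}$, $V_1\{d\}$ | $H_1\{0\}$ | $H_0\{-2\}$ |
| $Z^4$ | | $V_4\{d+2\}$ | $H_4\{2\}$, $V_3\{d\}$ | $H_3\{0\}$, $V_2\{d-2\}$ | $H_2\{-2\}$, $V_1\{d-4\}$ |
| $Z^5$ | | | $V_4\{2-d\}$ | $H_4\{2-2d\}$, $V_3\{-d\}$ | $H_3\{-2d\}$, $V_2\{-d-2\}$ |

We need only the following information about the arrows of type 3.

**Lemma 6.** *The only nonzero arrow out of $H^1_0$ is an arrow $f(x,y):H^1_0\to H^5_4$. It satisfies $f(x,x)=c\,x^{d-1}$ with $c\in\mathbb C^\times$.*

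*Proof.* **Step 1.** The arrow $H^1_0\to V^4_2$ has degree $2-d<d$, so it vanishes. By the table and Lemma 5, the remaining possible arrows out of $H^1_0$ are:

* a scalar $\kappa_3$ to $H^3_1$;
* a scalar $\kappa_4$ to $H^4_3$;
* a multiple $\kappa_5S$ to $V^5_3$;
* a homogeneous polynomial $f$, of polynomial degree $d-1$, to $H^5_4$.

The components of $\partial^2=0$ from $H^1_0$ to $H^3_0$, $H^4_2$ and $H^5_3$ read
$$\kappa_3\delta=0,\qquad \kappa_4\delta=0,\qquad \kappa_5\Delta\pm\kappa_4x^d=0.$$
So $\kappa_3=\kappa_4=\kappa_5=0$.

**Step 2.** Consider the arrows from $Z^1$ and $Z^2$ to $Z^4$. Those between an $H$ and a $V$ have degree $\pm(d-2)<d$, so they vanish. Apart from $\kappa_4=0$, the others are five scalars:
$$\lambda_1:H^2_0\to H^4_2,\quad \lambda_2:H^2_1\to H^4_3,\quad \lambda_3:V^2_1\to V^4_3,\quad \lambda_4:V^1_1\to V^4_4,\quad \lambda_5:H^1_1\to H^4_4 .$$
Four components of $\partial^2=0$ read
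$$\begin{aligned}
H^2_1\to H^4_2&:\ (\lambda_1\pm\lambda_2)\,\delta=0, &\qquad V^2_1\to H^4_3&:\ (\lambda_2\pm\lambda_3)\,S=0,\\
V^1_1\to V^4_3&:\ (\lambda_3\pm\lambda_4)\,\delta=0, & V^1_1\to H^4_4&:\ (\lambda_4\pm\lambda_5)\,S=0.
\end{aligned}$$
Thus the $\lambda_i$ agree up to sign. By Lemma 5, one of $\lambda_1,\lambda_2,\lambda_3$ is nonzero. Hence $\lambda_5\ne0$.

**Step 3.** The arrow $H^1_1\to V^5_4$ has degree $d$, so it equals $\kappa S$ for a scalar $\kappa$. The paths of length two from $H^1_1$ to $H^5_4$ pass through $H^1_0$, $H^4_4$ or $V^5_4$. Therefore
$$(x-y)f\pm\lambda_5x^d\pm\kappa\Delta=0\quad\text{in }A.$$
This relation has polynomial degree $d<N$, so it holds in $\mathbb C[x,y]$. Setting $y=x$ gives $N\kappa=\pm\lambda_5\neq0$. Differentiating in $y$ and then setting $y=x$ gives
$$f(x,x)=\pm\kappa\binom N2x^{d-1}\ne0. \qquad ∎$$

Let $\alpha:H\to\mathcal T$ be the inclusion of the object $H^1_0$. Let $\beta:H\to\mathcal T$ be the morphism $\pm cS$ into $V^5_4$. These have homological degree $0$, and quantum degrees $0$ and $2$ respectively. Neither is a chain map. Note that $\beta\delta=0$.

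**Corollary 7.** *For one choice of the sign of $\beta$, the morphism*
$$\phi=\alpha\Delta+\beta x^{d-1}:H\to\mathcal T$$
*is a chain map.*

*Proof.* The arrows out of $V^5_4$ are $\delta$ to $V^5_3$ and $S$ to $H^5_4$. The first kills $\beta$. Since $\delta\Delta=0$, we have $f\Delta=cx^{d-1}\Delta$. So the only possibly nonzero component of $\partial\phi$ is $cx^{d-1}\Delta\pm cx^{d-1}S^2$, at $H^5_4$. It vanishes for one choice of sign. ∎

The cycle described in the introduction is $\phi/(Nx^d)$.

## 5. The knot $P$

Lewark showed that $v_N(P)\in\{0,1\}$ [Le1]. The value $1$ was found for $N=3$ in [Le1] and for $N=5$ in [LL]; see also [CG]. We need it for all $N$.

**Proposition 8.** $v_N(P)=1$.

*Proof.* The complex $\operatorname{Den}(\mathcal T)$ computes $\mathrm{KR}(P)$. In it, each $H$ becomes $\mathbb C[x]\{-d\}$, on which $\delta$ acts as zero. Each $V$ becomes $A\{-2d\}$.

The only arrow into $H^1_0$ is $\delta$, which has become zero. Taking the $H^1_0$-component therefore defines a $\mathbb C[x]$-linear map
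$$\varepsilon:\mathrm{KR}^0(P)\to\mathbb C[x]\{-d\}.$$
The cycle $\operatorname{Den}(\phi)(1)$ equals $x^{d-1}\big(Nx\,\alpha(1)+\beta(1)\big)$. The chain groups are torsion-free, so $Nx\,\alpha(1)+\beta(1)$ is also a cycle. It has degree $2-d$, and $\varepsilon$ sends it to $Nx$. Hence $v_N(P)\le1$ by (F2). Since $\mathrm{KR}^0(P)$ has rank one, it also follows that $\varepsilon$ is nonzero on every non-torsion class.

Suppose that $v_N(P)\le0$. Then there is a homogeneous cycle $\psi$ of quantum degree at most $-d$ with $\varepsilon(\psi)\ne0$. Its degree must be exactly $-d$, and we may scale it so that its $H^1_0$-component is $1$.

Its $H^2_1$-component is a scalar. We make this component zero by subtracting a multiple of the boundary of $1\in\operatorname{Den}(V^2_1)$. By the table:

* the $H^4_4$-component of $\psi$ is zero;
* the $V^4_3$-component is a scalar $t$;
* the $V^5_4$-component is a polynomial $r\in A$ of polynomial degree $d-1$.

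Now use Lemma 6 to read off three components of $\partial\psi=0$. At $H^4_3$ we get $t=0$. At $V^5_3$ we then get $\delta r=0$, so $r=0$ because $d<N$. At $H^5_4$ we then get $cx^{d-1}=0$, a contradiction. ∎

Combining Proposition 8 with (2) gives
$$v_N(K_m)\ge m-d. \tag{5}$$

## 6. The knots $K_m$

Put $M=\max(m,d)$. We construct a non-torsion class of degree $2M-3d$ in $\mathrm{KR}(K_m)$, and we show that there is none of degree less than $-d$.

### 6.1. Dividing the product cycle

We identify $H^{*m}$ with $H$. Under this identification, $*$ is the usual multiplication on $\operatorname{End}(H)=A$.

For $J\subset\{1,\dots,m\}$, let $\gamma_J:H\to\mathcal T^{*m}$ be the $*$-product with $\beta$ in the positions in $J$ and $\alpha$ in the others. It has quantum degree $2|J|$.

**Lemma 9.** *The morphism*
$$\Phi=N^{m-1}\gamma_\emptyset\,\Delta\,x^{M-d}+\sum_{J\ne\emptyset}N^{m-|J|}\,\gamma_J\,x^{M-|J|}$$
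*is a chain map $H\to\mathcal T^{*m}$ of quantum degree $2M$, and $\Phi\delta=0$.*

*Proof.* All exponents are nonnegative by the choice of $M$, and every term has degree $2M$.

If $J\neq\emptyset$, then $\gamma_J\delta=0$, because $\delta$ can be applied in a position occupied by $\beta$. Also $\Delta\delta=0$. Hence $\Phi\delta=0$.

Since $\Delta\equiv Nx^d$ modulo $\delta$, the same two facts give
$$\Delta^2=Nx^d\Delta,\qquad \gamma_J\Delta=N\gamma_Jx^d\quad(J\ne\emptyset).$$
These are the relations $e^2=e$ and $\gamma_Je=\gamma_J$ for Gornik's idempotent. Expanding the chain map $\phi^{*m}$, we get
$$\phi^{*m}=\sum_J\gamma_J\,\Delta^{m-|J|}x^{(d-1)|J|}
=N^{m-1}\gamma_\emptyset\,\Delta\,x^{dm-d}+\sum_{J\ne\emptyset}N^{m-|J|}\gamma_J\,x^{dm-|J|}.$$
Thus $\Phi x^{dm}=\phi^{*m}x^M$, and so $(\partial\Phi)x^{dm}=0$. By (F3), $x$ acts injectively, so $\partial\Phi=0$. ∎

### 6.2. A map in the other direction

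Let $\iota:H\to Z_1$ be the inclusion of $H_0$. It is a chain map.

**Lemma 10.** *There is a degree-preserving chain map $\mu:Z_1*Z_1\to Z_1$ with $\mu\circ(\iota*1)=1$.*

*Proof.* We extend the identity map of the subcomplex $H_0*Z_1=Z_1$ in two steps.

The subcomplex $[H_1*Z_1\to H_0*Z_1]$ is the cone of $x_{NW}-x_{SW}$ acting on $Z_1$. This endomorphism is null-homotopic, a homotopy being the identity morphism $H_0\to H_1$. So the identity of $Z_1$ extends over this subcomplex.

The obstruction to extending further over $V_1*Z_1$ is the homotopy class of a chain map $V*Z_1\to Z_1$ of odd homological degree. Now
$$V*Z_1=\big[V*V\to V\xrightarrow{0}V\big],$$
where the first arrow merges a circle into an arc and is split surjective. So $V*Z_1$ is homotopy equivalent to a direct sum of shifted copies of $V$ in homological degrees $-2$ and $0$. Likewise,
$$\operatorname{Hom}(V,Z_1)=\big[A\twoheadrightarrow\mathbb C[x]S\xrightarrow{0}\mathbb C[x]S\big]$$
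has homology only in degrees $-2$ and $0$. Hence every chain map $V*Z_1\to Z_1$ of odd degree is null-homotopic, and the obstruction vanishes. ∎

No arrow enters $Z^1$ from another block, so the projection $\pi:\mathcal T\to Z^1=Z_1$ is a chain map. It satisfies $\pi\alpha=\iota$ and $\pi\beta=0$. Composing $\pi^{*m}$ with iterates of $\mu$ gives a degree-preserving chain map
$$\rho:\mathcal T^{*m}\to Z_1\qquad\text{with}\qquad \rho\,\Phi=N^{m-1}\,\iota\,\Delta\,x^{M-d}. \tag{6}$$

### 6.3. Proof of Theorem 1

For a complex $X$ with antiparallel boundary, put $\mathcal K(X)=\operatorname{Num}(X*\mathcal Q)$. Explicitly,
$$\mathcal K(X)=\big[\operatorname{Num}(X)(0,-d)\xrightarrow{\,x_{NW}-x_{SW}\,}\operatorname{Num}(X)(1,-d-2)\longrightarrow\operatorname{Den}(X)(2,-2d-2)\big].$$
By (F4), the complex $\mathcal K(\mathcal T^{*m})$ computes $\mathrm{KR}(K_m)$.

**Upper bound.** Consider $1\in\operatorname{Num}(H)=A\{-2d\}$. Let $\xi=\operatorname{Num}(\Phi)(1)$, placed in the first column of $\mathcal K(\mathcal T^{*m})$. It is a cycle of that column because $\Phi$ is a chain map. It maps to zero in the second column because $\Phi\delta=0$. So $\xi$ is a cycle, of quantum degree $2M-3d$.

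Apply $\rho$ and project to the first column of $\mathcal K(Z_1)$, which is a quotient complex. The homology of that column in homological degree $0$ is $A/\delta=\mathbb C[x]$, up to shift. By (6), the image of $\xi$ there is
$$N^{m-1}\Delta x^{M-d}=N^mx^M.$$
So $[\xi]$ is not torsion, and (F2) gives
$$v_N(K_m)\le M-d=\max(0,m-d). \tag{7}$$

**Lower bound.** By Lemma 4 and (1), $\mathcal K(Z_1)$ computes the homology of the 2-component unlink, shifted by $\{-d\}$. This homology is $A\{-3d\}$. The NW and NE ends of $F(\sigma^{-2})$ lie on different components of the unlink, so $x_{NW}-x_{NE}$ acts on it as $\delta$.

The induced map
$$\rho_*:\mathrm{KR}^0(K_m)\to A\{-3d\}$$
preserves degree and commutes with $x_{NW}$ and $x_{NE}$. We have just seen that it is nonzero on $[\xi]$. Its source has rank one and its target is torsion-free over $\mathbb C[x]$. So it is nonzero on every non-torsion class.

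Since $K_m$ is a knot, $x_{NW}-x_{NE}$ acts as zero on its homology. The image of $\rho_*$ therefore lies in the annihilator of $\delta$, which is $\Delta A\{-3d\}$. This module vanishes in degrees below $2d-3d=-d$. By (F2),
$$v_N(K_m)\ge0. \tag{8}$$

Inequalities (5), (7) and (8) give $v_N(K_m)=\max(0,m+1-N)$ for $N\ge3$. Together with (3), this proves Theorem 1. ∎

## 7. Proof of Theorem 2

We first realise the required values by arbitrary knots.

(a) By Theorem 1, the matrix $\big(v_N(K_m)\big)_{2\le N,m\le n}$ is triangular with ones on the diagonal. The homomorphism $\tau+v_2$ vanishes on every $K_m$. Hedden and Ording [HO] showed that the 2-twisted positive Whitehead double of the positive trefoil has $\tau=0$ and $s_2=2$. On that knot, $\tau+v_2=-1$. Hence $(\tau+v_2,v_2,\dots,v_n)$ is onto $\mathbb Z^n$, and so is $(\tau,v_2,\dots,v_n)$.

(b) Let $K_0$ be the unknot. Taking second differences in Theorem 1 shows that, for $n\ge2$, the concordance class
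$$[K_n]-2[K_{n-1}]+[K_{n-2}]$$
has $v_n=1$ and $v_N=0$ for all $N\ne n$. Moreover, $v_N(P)=1$ for all $N\ge2$, and the negative trefoil has $v_N=N-1$. These sequences generate the group of eventually affine integer sequences.

It remains to replace a given knot $K$ by a topologically slice knot with the same slice-torus invariants. (For a similar statement, see [Le2, Theorem 1.4].) Borodzik and Feller proved that $K$ is topologically concordant to a strongly quasipositive knot $K'$ [BF]. Let $g$ be the genus of $K'$. Every slice-torus invariant equals twice the genus on strongly quasipositive knots [Li, Le1].

Let $W$ be the untwisted positive Whitehead double of the positive trefoil. It is strongly quasipositive of genus one [Ru] and topologically slice [FQ]. The class $[K]-[K']+g[W]$ is therefore topologically slice, and every slice-torus invariant takes the same value on it as on $K$. ∎
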